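\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{mathrsfs}
\usepackage[left=1.4in,top=1in,right=1.4in,bottom=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\XX}{\mathscr X}
\newcommand{\QQ}{\mathscr Q}
\newcommand{\CC}{\mathscr C}
\newcommand{\UU}{\mathscr U}
\newcommand{\OO}{\mathscr O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\W}{\mathsf W}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ol}[1]{\overline{#1}}
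\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Irrational varieties with rational reductions]{Stably irrational varieties with rational reduction at almost all places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every global field we construct a smooth projective variety that
is not stably rational over the algebraic closure, although its
reduction at all but finitely many places is rational over the residue
field. In particular, for every prime $p$ there is a smooth projective
family over a curve over $\ol{\F}_p$ whose closed fibres are all
rational and whose geometric generic fibre is not stably rational. The
examples come from Brauer classes on products of elliptic curves that
are wildly ramified at one place.
\end{abstract}

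\maketitle

\section{Introduction}

If a variety over a global field is geometrically rational, then so are
almost all of its reductions. We are concerned with the converse, that
is, with the question whether rationality can be tested over finite
fields. We show that it cannot: there is a smooth projective variety
$X$ over $\Q$ such that (1) the reduction of $X$ modulo $p$ is rational
over $\F_p$ for all but finitely many primes $p$, and (2) $X_\C$ is not
stably rational, and does not even have universally trivial $\CH_0$.
Such varieties exist over every global field, of any characteristic
(Theorem~\ref{tMain}).

The closest results we know are the following. Hassett, Pirutka and
Tschinkel \cite{HPT18} found smooth complex families with a dense set of
rational fibres and a stably irrational very general fibre. Frei,
Hassett and V\'arilly-Alvarado \cite{FHV22} used the jumping of the
Picard rank modulo $p$ to show that Brauer classes on suitable K3
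surfaces over number fields vanish at a set of places of positive
density, and deduced that certain cubic fourfolds have rational
reduction at those places; see also \cite{MT25}. Frei and Ji \cite{FJ24}
gave a threefold that is rational at all places and irrational over
$\Q$, but it is rational over $\ol{\Q}$. As far as we know, no
geometrically irrational variety with rational reduction at almost all
places was known over any global field. The paper is organized as
follows.

Section~\ref{sBackground} recalls what we need about zero-cycles, Weil
restrictions and cyclic algebras.

In Section~\ref{sObstruction} we prove a criterion,
Theorem~\ref{tCriterion}, for stable irrationality in terms of a
degeneration to characteristic $p$. The obstruction is a symbol in
Milnor K-theory modulo $p$, and no resolution or alteration of the
special fibre is required.

Section~\ref{sReference} provides two special fibres to which the
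criterion applies: a quadric bundle in characteristic $2$, and a
Severi--Brauer scheme in any characteristic $p>0$.

In Section~\ref{sVanishing} we show how homomorphisms between elliptic
curves split certain cyclic algebras on their products. Since an
elliptic curve over a finite field always has extra endomorphisms, this
is the source of the rational reductions.

Section~\ref{sNumberField} contains the example over a number field. We
write down seven conics over products of elliptic curves such that at
almost every prime at least one of them acquires a point, while all
seven are wildly ramified at a place above~$2$. We combine them into a
single quadric and pass to a rational base by a Weil restriction.

In Section~\ref{sFunctionField} we treat function fields of
characteristic $p$, where a single algebra of degree $p$ suffices.
Section~\ref{sGlobal} deduces the result for arbitrary global fields.

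\section{Background on zero-cycles, Weil restrictions and cyclic algebras}\label{sBackground}

A \emph{variety} is a geometrically integral quasi-projective scheme
over a field. A variety over a global field spreads out over a ring of
$S$-integers, and any two such models agree at almost all (that is, all
but finitely many) places. We can therefore speak of its reductions at
almost all places. Birational varieties have birational reductions at
almost all places.

\subsection{Zero-cycles.}

A smooth projective variety $X$ over a field $k$ is \emph{universally
$\CH_0$-trivial} if $\deg\colon \CH_0(X_F)\to\Z$ is an isomorphism for
every field extension $F/k$. This holds if $X$ is retract rational, in
particular if $X$ is stably rational \cite[Lemme~1.5]{CTP16}. For any
variety $V$ over $k$ we write $\delta_V\in\CH_0(V_{k(V)})$ for the class
of the generic point.

We use the specialization method of \cite{Voi15} and \cite{CTP16} for
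families that need not be proper, as in \cite[\S3]{LS24}.

\begin{lemma}\label{lSpecialization}
Let $R$ be a discrete valuation ring with fraction field $K$ and residue
field $k$, and let $\XX$ be a flat quasi-projective $R$-scheme with
geometrically integral fibres. Suppose that $\XX_{\ol K}$ is birational
to a smooth projective universally $\CH_0$-trivial variety $X$. Then
there are a finite extension $k'/k$ and a zero-cycle $z$ on
$V=\XX_{k'}$ such that $\delta_V=z_{k'(V)}$ in $\CH_0(V_{k'(V)})$.
\end{lemma}

\begin{proof}
Let $Z$ be a projective closure of $\XX_{\ol K}$. Since $X$ is smooth,
the closure of the graph of the birational map induces homomorphisms
$\CH_0(X_F)\to\CH_0(Z_F)$ that are compatible with field extensions and
send $\delta_X$ to $\delta_Z$, cf.\ \cite[Lemma~2.4]{Sch19}. As
$\delta_X$ is the class of a $\ol K$-point, the class of the generic
point of $\XX_{\ol K}$ comes from a zero-cycle defined over $\ol K$. This
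relation holds over a finite extension of $K$. Replacing $R$ by a
discrete valuation ring of that extension dominating $R$ changes $k$ by
a finite extension, so we may assume that
$\delta_{\XX_K}=y_{K(\XX_K)}$ for a zero-cycle $y$ on $\XX_K$.

Put $V=\XX_k$. The local ring $A$ of $\XX$ at the generic point of $V$ is
a discrete valuation ring with the same uniformizer as $R$, with
fraction field $K(\XX_K)$ and residue field $k(V)$. The specialization
homomorphism \cite[\S20.3]{Ful98} of the $A$-scheme $\XX\times_R A$ sends
$\delta_{\XX_K}$ to $\delta_V$, because these are the two fibres of a
section. It sends $y_{K(\XX_K)}$ to $z_{k(V)}$, where $z$ is the
specialization of $y$.
\end{proof}

\subsection{Weil restrictions.}

Let $B\to B'$ be a finite \'etale ring homomorphism and $Y$ a projective
$B'$-scheme. The Weil restriction $\Res_{B'/B}Y$ is a projective
$B$-scheme whose formation commutes with base change. If $\Spec B'$ is a
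disjoint union of copies of $\Spec B$, it is the fibre product over $B$
of the corresponding parts of $Y$; see \cite[\S7.6]{BLR90}. This
description applies \'etale locally on $B$. Hence if $Y$ is flat over
$B'$ with geometrically integral fibres, or smooth over $B'$, the same is
true of $\Res_{B'/B}Y$ over $B$.

\begin{lemma}\label{lWeilRational}
Let $M$ be a finite \'etale algebra over a field $F$ and $Y$ a projective
$M$-scheme that is a rational variety over every field factor of $M$.
Then $\Res_{M/F}Y$ is rational over $F$.
\end{lemma}

\begin{proof}
We may assume that $M$ is a field. The functor $\Res_{M/F}$ preserves
dense open immersions and carries affine spaces to affine spaces.
\end{proof}

In positive characteristic we will need the following case of resolution
of singularities. It follows from Gabber's modification theorem
\cite[Exp.~VIII, Thm.~1.1]{ILO14} and the resolution of log regular
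schemes \cite{Niz06}; see also \cite{Be17}.

\begin{theorem}\label{tTame}
Let $Y$ be a smooth projective scheme over an algebraically closed field.
Let $G$ be a finite abelian group, of order invertible in that field,
that acts generically freely on $Y$ with irreducible quotient. Then $Y/G$
is birational to a smooth projective variety.
\end{theorem}

\subsection{Cyclic algebras in characteristic $p$.}

For elements $a,b$ of a commutative $\F_p$-algebra $B$, let $\W(a,b)$ be
the $B$-algebra with generators $i,j$ and relations
\[
i^p=a,\qquad j^p=b,\qquad ji-ij=1 .
\]
It is a base change of the Weyl algebra over its centre. Hence it is an
Azumaya algebra of degree $p$, with basis $i^kj^l$, $0\le k,l<p$
\cite{Rev73}. Translating and rescaling the generators gives
\begin{equation}\label{fWeyl}
\W(a+c^p,b+d^p)\simeq\W(a,b),\qquad \W(e^pa,b)\simeq\W(a,e^pb)
\end{equation}
for $c,d\in B$ and $e\in B^\times$.

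Suppose that $B$ is a field and $b\ne0$. The element $z=ij$ satisfies
$z^p-z=ab$ and $jzj^{-1}=z+1$, so that
\begin{equation}\label{fCyclic}
\W(a,b)\simeq[ab,b).
\end{equation}
Here $[c,b)$ is the cyclic algebra attached to the Artin--Schreier
extension $z^p-z=c$ and the element $b$. It depends on $b$ only up to
$p$-th powers, and it is split if $b$ is a norm from that extension
\cite[\S2.5, \S4.7]{GS06}.

\section{Wild ramification at infinity and an obstruction to stable rationality}\label{sObstruction}

In this Section $k$ is a finite field of characteristic $p$, and
$\T=\Spec k[t_1^{\pm1},\dots,t_n^{\pm1}]$ with $n\ge2$. We write $K_n$
for Milnor K-theory.

Let $L$ be a field containing $k$ and $w$ a discrete valuation of $L$,
with residue field $\kappa$ and uniformizer $\varpi$. The \emph{initial
form} of $a\in L^\times$ is
\[
\ini(a)=\ol{a\varpi^{-w(a)}}\cdot\tau^{w(a)}\in\kappa(\tau)^\times,
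\]
where $\tau$ is a variable. The map $\ini$ is multiplicative. Changing
$\varpi$ composes it with an automorphism of $\kappa(\tau)$.

\begin{definition}\label{dIndependent}
We call $t=(t_1,\dots,t_n)\in\T(L)$ \emph{independent at $w$} if the
elements $\ini(t_1),\dots,\ini(t_n)$ are $p$-independent in
$\kappa(\tau)$. This means that their monomials with exponents between
$0$ and $p-1$ are linearly independent over $\kappa(\tau)^p$.
Equivalently, the wedge product of their differentials is nonzero in
$\Omega^n_{\kappa(\tau)/\F_p}$.
\end{definition}

\begin{lemma}\label{lIndependent}
Let $t\in\T(L)$.
\begin{enumerate}
\item Suppose that $t$ is independent at $w$. Let $c_1,\dots,c_r\in\Z^n$
be pairwise distinct modulo $p$, and let $b_1,\dots,b_r\in L$ be not all
zero. Then $\sum_j t^{c_j}b_j^p$ is nonzero, of valuation
$\min_j w(t^{c_j}b_j^p)$.
\item Suppose that $t$ is not independent at $w$. Then for all
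$f\in L^\times$ the tame symbol $\partial_w\{f,t_1,\dots,t_n\}$ lies in
$pK_n(\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the initial forms of the terms of least valuation are linearly
independent over $\kappa(\tau)^p$, so they do not cancel.

For (2), let $\partial_\tau$ be the tame symbol of $\kappa(\tau)$ at
$\tau=0$. We have
\[
\partial_w\{a_0,\dots,a_n\}=\partial_\tau\{\ini(a_0),\dots,\ini(a_n)\}.
\]
Indeed, by multilinearity, anticommutativity and the relation
$\{x,x\}=\{x,-1\}$, it is enough to check this when $a_1,\dots,a_n$ are
units and $a_0$ is a unit or $\varpi$, where it is the definition. By the
theorem of Bloch--Gabber--Kato \cite[Thm.~2.1]{BK86}, the map
$d\log\colon K_n(F)/p\to\Omega^n_{F/\F_p}$ is injective for every field
$F$ of characteristic $p$. Hence $\{\ini(t_1),\dots,\ini(t_n)\}$ is
divisible by $p$, and (2) follows.
\end{proof}

\begin{definition}\label{dWild}
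A morphism $V\to\T$ is \emph{wild at infinity} if the following holds for
all $(L,w)$ as above. Whenever $t\in\T(L)$ lifts to $V(L)$ and some
$w(t_i)$ is nonzero, $t$ is not independent at $w$.
\end{definition}

Note that if $V\to\T$ is wild at infinity, then so is every composition
$V'\to V\to\T$.

\begin{proposition}\label{pPairing}
Let $V\to\T$ be proper and wild at infinity, and let $F/k$ be a field
extension. Sending a closed point $x\in V_F$ to
$N_{F(x)/F}\{t_1(x),\dots,t_n(x)\}$ defines a homomorphism
\[
\Theta\colon\CH_0(V_F)\longrightarrow K_n(F)/p .
\]
\end{proposition}

\begin{proof}
Let $C\subset V_F$ be a closed integral curve, $L=F(C)$ and
$f\in L^\times$. We have to show that $\Theta(\mathrm{div}f)=0$. The
reciprocity law for Milnor K-theory \cite[Prop.~2.2, Rem.~2.4]{Ro96} says
that
\begin{equation}\label{fReciprocity}
\sum_w N_{\kappa(w)/F}\,\partial_w\{f,t_1,\dots,t_n\}=0,
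\end{equation}
where $w$ runs over the discrete valuations of $L$ trivial on $F$.

If some $w(t_i)$ is nonzero, the corresponding term is divisible by $p$
by Lemma~\ref{lIndependent}(2). Since $V\to\T$ is proper, the remaining
$w$ are exactly those with a centre $x$ on $C$. For these we have
$\partial_w\{f,t_1,\dots,t_n\}=w(f)\{t_1(x),\dots,t_n(x)\}$. Moreover
\[
\ord_x(f)=\sum_{w\mapsto x}[\kappa(w):F(x)]\,w(f)
\]
by \cite[Ex.~1.2.3]{Ful98}. Thus the left hand side of
\eqref{fReciprocity} equals $\Theta(\mathrm{div}f)$ modulo~$p$.
\end{proof}

\begin{theorem}\label{tCriterion}
Let $R$ be a discrete valuation ring with fraction field $K$ and finite
residue field $k$, and let $\XX$ be a flat quasi-projective $R$-scheme
with geometrically integral fibres. Assume that the special fibre $V$
admits a proper dominant morphism $V\to\T$ such that:
\begin{enumerate}
\item the extension $k(V)/k(\T)$ is separable;
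\item $V\to\T$ is wild at infinity.
\end{enumerate}
Then no smooth projective variety birational to $\XX_{\ol K}$ is
universally $\CH_0$-trivial.
\end{theorem}

\begin{proof}
Suppose otherwise. The hypotheses on $V$ are preserved by finite
extensions of $k$, so by Lemma~\ref{lSpecialization} we may assume that
$\delta_V=z_F$, where $F=k(V)$ and $z$ is a zero-cycle on $V$. We apply
$\Theta$. The coordinates $t_i$ of the points of $z$ lie in finite fields
and are therefore $p$-th powers, so $\Theta(z_F)=0$. On the other hand
$\Theta(\delta_V)=\{t_1,\dots,t_n\}$. By (1), the form
$d\log t_1\wedge\dots\wedge d\log t_n$ is nonzero on $F$, so this symbol
is nonzero in $K_n(F)/p$. This is a contradiction.
\end{proof}

\begin{remark}
Degeneration to characteristic $p$, with differential forms as the
obstruction, is due to Koll\'ar \cite{Ko95} and Totaro \cite{To16}. For
conic bundles it was carried out in characteristic $2$, with $2$-torsion
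Brauer classes as the obstruction, in \cite{ABBB21}. The idea of using
the symbol of the coordinates of a torus, and of arranging for it to
vanish over the boundary, is Schreieder's \cite{Sch19}.
\end{remark}

\section{Quadric bundles and Severi--Brauer schemes that are wild at infinity}\label{sReference}

We keep the notation of Section~\ref{sObstruction}. Consider the Laurent
polynomials with integer coefficients
\begin{equation}\label{fS}
\Phi=t_1+\dots+t_n+(t_1\cdots t_n)^{-1},\qquad
s_1=t_1\Phi^{pn},\qquad s_2=t_2\Phi^{pn}.
\end{equation}
The origin is an interior point of the Newton polytope of $\Phi$.
Valuation estimates of this kind are used to control the boundary in
\cite{Sch19}, \cite{Ho26} and \cite{BBPZ26}.

The elements $s_1$ and $s_2$ are algebraically independent over any field
$k_0$. Indeed, $s_1/s_2=t_1/t_2$, the field $k_0(t_1/t_2)$ is
algebraically closed in $k_0(t_1,\dots,t_n)$, and $s_1$ does not lie in
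it because $s_1$ is not homogeneous of degree $0$.

\begin{lemma}\label{lNegative}
Suppose that $t\in\T(L)$ is independent at $w$ and that some $w(t_i)$ is
nonzero. Then $\Phi(t)\neq0$, and $w(s_1)$ and $w(s_2)$ are negative.
\end{lemma}

\begin{proof}
Put $w_i=w(t_i)$ and
$\mu=-\min(w_1,\dots,w_n,-\sum_i w_i)$, so that $\mu>0$. The exponents of
the monomials of $\Phi$ are pairwise distinct modulo $p$, hence
$w(\Phi)=-\mu$ by Lemma~\ref{lIndependent}(1). From $w_j\ge-\mu$ and
$\sum_j w_j\le\mu$ we get $w_i\le n\mu$. Thus
$w(s_i)\le n\mu-pn\mu<0$ for $i=1,2$.
\end{proof}

\begin{proposition}\label{pQuadricWild}
Let $p=2$ and $n=5$, and let $\lambda_1,\dots,\lambda_7$ be distinct
square-free monomials in $t_3,t_4,t_5$. Define
$V\subset\T\times\P^{20}$ by
\begin{equation}\label{fSpecialQuadric}
\sum_{\nu=1}^7\lambda_\nu\bigl(\xi_\nu^2+s_1\eta_\nu^2+s_2\zeta_\nu^2\bigr)
+\lambda_7\eta_7\zeta_7=0 .
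\end{equation}
Then $V\to\T$ is flat, has geometrically integral fibres, and is wild at
infinity.
\end{proposition}

\begin{proof}
Every geometric fibre has an equation $\eta_7\zeta_7=\ell^2$, where
$\ell$ is a linear form in which $\xi_7$ occurs. This proves the first
two assertions.

Consider a point of $V(L)$ whose image $t$ is independent at $w$, with
some $w(t_i)\ne0$. The $21$ diagonal terms in \eqref{fSpecialQuadric} are
squares multiplied by the monomials $\lambda_\nu$, $\lambda_\nu t_1$,
$\lambda_\nu t_2$, whose exponents are pairwise distinct modulo $2$.
These terms do not all vanish, because $\Phi(t)\ne0$. By
Lemma~\ref{lIndependent}(1), their sum has finite valuation $m$, and each
of them has valuation at least $m$. But Lemma~\ref{lNegative} gives
\[
2w(\lambda_7\eta_7\zeta_7)
=w(\lambda_7s_1\eta_7^2)+w(\lambda_7s_2\zeta_7^2)-w(s_1s_2)>2m ,
\]
which contradicts \eqref{fSpecialQuadric}.
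\end{proof}

\begin{proposition}\label{pWeylWild}
Let $p$ be arbitrary, $n=2$ and $c_1,c_2\in k^\times$. Then the
Severi--Brauer scheme of $\W(c_1s_1,c_2s_2)$ over $\T$ is wild at
infinity.
\end{proposition}

\begin{proof}
Let $t\in\T(L)$ be independent at $w$, with some $w(t_i)\ne0$, and put
$a=c_1s_1(t)$, $b=c_2s_2(t)$. It suffices to show that the $L$-algebra
$\W(a,b)$ has no zero divisors. We have $w(ab)<0$ by
Lemma~\ref{lNegative}. Since $a$ and $b$ differ from $t_1$ and $t_2$ by
$p$-th powers, the roots $I=\ini(a)^{1/p}$ and $J=\ini(b)^{1/p}$ generate
a field of degree $p^2$ over $\kappa(\tau)$.

For $c\in L^\times$ and $k,l\ge0$, give the term $c\,i^kj^l$ the value
$w(c)+(kw(a)+lw(b))/p$ and the initial form $\ini(c)I^kJ^l$. Both are
unchanged when we replace $i^p$ by $a$ or $j^p$ by $b$. For a nonzero
$x\in\W(a,b)$, written in the standard basis, let $\ini(x)$ be the sum of
the initial forms of its terms of least value. It is nonzero.

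The relation $ji=ij+1$ and the inequality $w(ab)<0$ show that
\[
(c\,i^kj^l)(c'\,i^{k'}j^{l'})=cc'\,i^{k+k'}j^{l+l'}
+\text{terms of strictly larger value}.
\]
So for nonzero $x$ and $y$, the initial forms of the terms of least value
in the expansion of $xy$ add up to $\ini(x)\ini(y)\ne0$. Hence $xy\ne0$.
\end{proof}

\section{Cyclic algebras on products of elliptic curves}\label{sVanishing}

Homomorphisms between elliptic curves are known to kill Brauer classes on
their product, see \cite{SZ12}. We need this over the ground field
itself, so we give a direct argument.

Let $E$ be an elliptic curve over a field $F$ with origin $O$, and let
$P\in E(F)$ have prime order $\ell$. We call $g\in F(E)$ a
\emph{normalized function for $P$} if
$\mathrm{div}(g)=\ell(P)-\ell(O)$ and the value of $z^\ell g$ at $O$ is
an $\ell$-th power in $F$, where $z$ is a uniformizer at $O$. The last
condition does not depend on $z$.

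\begin{lemma}\label{lNorm}
Let $g$ be a normalized function for $P$, and let $F'/F$ be a cyclic
extension of degree $\ell$ with generator $\sigma$. Suppose that there is
a point $Q\in E(F')$ with $\sigma Q=Q+P$. Then $g$ is a norm from $F'(E)$
to $F(E)$.
\end{lemma}

\begin{proof}
The divisor $(P)-(O)+(Q)-(\sigma Q)$ has degree $0$ and sum $O$, so it is
the divisor of some $h\in F'(E)$. Neither $Q$ nor $\sigma Q$ is
$F$-rational, so $h$ has a simple pole at $O$. We scale $h$ so that $zh$
has value $1$ there. The norm $N(h)$ has divisor $\ell(P)-\ell(O)$, and
$z^\ell N(h)$ has value $1$ at $O$. Therefore $g=c^\ell N(h)=N(ch)$ for
some $c\in F^\times$.
\end{proof}

We now make this explicit for $\ell=2$. Let $F$ be a field of
characteristic not $2$, and let $u\in F^\times$ satisfy $u^3\ne1,-8$. Put
$a(u)=u^2+2/u$ and
\begin{align*}
g_u(x)&=4x^3+(a(u)x+1)^2=(1+u^2x)\,r_u(x),\\
r_u(x)&=1+\Bigl(u^2+\frac4u\Bigr)x+\frac4{u^2}x^2 .
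\end{align*}
The discriminant of $g_u$ is $16(a(u)^3-27)=16(u^3-1)^2(u^3+8)/u^3$, so
\[
E_u\colon\quad y^2=g_u(x)
\]
is an elliptic curve. It depends only on $a(u)$, and it has the point
$P_u=(-u^{-2},0)$ of order $2$. Using the uniformizer $2x/y$, we see that
$1+u^2x$ is a normalized function for $P_u$.

Put $u'=-2/u$, so that $u''=u$, and let $x'=x(x+u)/(1+u^2x)$. Expanding,
one finds
\begin{equation}\label{fIsogeny}
1+u'^2x'=\frac{g_u(x)}{(1+u^2x)^2},\qquad
r_{u'}(x')=\Bigl(\frac{1+2x/u+ux^2}{1+u^2x}\Bigr)^2 .
\end{equation}
Hence
\[
\varphi_u\colon E_u\to E_{u'},\qquad
(x,y)\mapsto\Bigl(x',\ y\,\frac{1+2x/u+ux^2}{(1+u^2x)^2}\Bigr)
\]
is an isogeny of degree $2$ with kernel $\{O,P_u\}$. By the first
identity in \eqref{fIsogeny}, it sends the other two points of order $2$
to $P_{u'}$, and it identifies $F(E_u)$ with
$F(E_{u'})\bigl(\sqrt{1+u'^2x'}\bigr)$.

\begin{proposition}\label{pConicSplit}
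Let $E_u$ and $E_{\tilde u}$ be two such curves over $F$, with
coordinates $(x_1,y_1)$ and $(x_2,y_2)$. Suppose that there is a
homomorphism $\psi\colon E_u\to E_{\tilde u}$ over $F$ with
$\psi(P_u)=O$ and $\psi(E_u[2])=\{O,P_{\tilde u}\}$. Then the quadratic
form
\[
\langle1,\,-(1+u^2x_1),\,-(1+\tilde u^2x_2)\rangle
\]
is isotropic over $F(E_u\times E_{\tilde u})$.
\end{proposition}

\begin{proof}
We can write $\psi=\psi_1\circ\varphi_u$ with
$\psi_1\colon E_{u'}\to E_{\tilde u}$, and then
$\psi_1(P_{u'})=P_{\tilde u}$. The isogeny $\varphi_{u'}$ identifies
$F(E_{u'})$ with $F(E_u)\bigl(\sqrt{1+u^2x_1}\bigr)$, and the nontrivial
automorphism $\sigma$ of this extension is translation by $P_{u'}$. Let
$Q$ be $\psi_1$, viewed as an $F(E_{u'})$-point of $E_{\tilde u}$. Then
$\sigma Q=Q+P_{\tilde u}$. By Lemma~\ref{lNorm}, applied over $F(E_u)$,
the function $1+\tilde u^2x_2$ is a norm from
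$F(E_u\times E_{\tilde u})\bigl(\sqrt{1+u^2x_1}\bigr)$.
\end{proof}

\section{An example over a number field}\label{sNumberField}

\begin{definition}\label{dData}
Let $a=2^{3/5}$, let $u_1,u_2,u_3$ be the roots of $u^3-au+2$, and put
$u_0=-2/u_1$. Fix a valuation $v$ of $\ol\Q$ with $v(2)=1$. The Newton
polygon shows that we can number the roots so that
\begin{equation}\label{fValuations}
v(u_1)=\tfrac25,\qquad v(u_2)=v(u_3)=\tfrac3{10},\qquad v(u_0)=\tfrac35 .
\end{equation}
Let $\varepsilon=2/(u_2u_0)$, so that $v(\varepsilon)=\frac1{10}$. Put
$K=\Q(u_1,u_2,u_3,\sqrt\varepsilon)$, and let $R\subset K$ be the
valuation ring of $v$, with maximal ideal $\mm$ and residue field $k$.
Finally, let $(i_\nu,j_\nu)$, for $\nu=1,\dots,7$, be the pairs
\[
(1,1),\ (2,2),\ (3,3),\ (1,2),\ (1,3),\ (2,3),\ (2,0),
\]
in this order.
\end{definition}

We have $a(u_i)=a$ for $i=1,2,3$, and $a^3\ne27$. So $E_{u_1}$, $E_{u_2}$
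and $E_{u_3}$ are one and the same elliptic curve $E$. The $u_i$ are
distinct and nonzero with sum zero, so their squares are distinct, and
$P_{u_1},P_{u_2},P_{u_3}$ are the three points of order $2$ on $E$. We
write $E'=E_{u_0}$ and $a'=a(u_0)=u_0^2-u_1\in R$.

We use the notation \eqref{fS} with $p=2$ and $n=5$, and the monomials
$\lambda_\nu$ of Proposition~\ref{pQuadricWild}. Put
$x_1=\varepsilon s_1$ and $x_2=\varepsilon s_2$. Over
$K(t)=K(t_1,\dots,t_5)$, consider the smooth quadric $Q\subset\P^{20}$
defined by
\begin{equation}\label{fQuadric}
\mathop{\perp}_{\nu=1}^7\ \lambda_\nu\,
\langle1,\,-(1+u_{i_\nu}^2x_1),\,-(1+u_{j_\nu}^2x_2)\rangle
\end{equation}
and the \'etale algebra of degree $8$
\begin{equation}\label{fM}
M=K(t)[y_1,y_2,y_3]\big/
\bigl(y_1^2-g_{u_1}(x_1),\ y_2^2-g_{u_1}(x_2),\ y_3^2-g_{u_0}(x_2)\bigr).
\end{equation}
By Hironaka's theorem there is a smooth projective variety $X$ over $K$
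whose function field is that of $\Res_{M/K(t)}Q_M$. Its dimension is
$5+8\cdot19=157$. The rest of this Section is devoted to the following
statement.

\begin{theorem}\label{tNumberField}
The variety $X$ has the following properties:
\begin{enumerate}
\item\label{iRational} at almost all primes of $K$, the reduction of $X$
is rational over the residue field;
\item\label{iIrrational} $X_{\ol K}$ is not universally $\CH_0$-trivial.
\end{enumerate}
\end{theorem}

\subsection{The reductions of $X$ are rational.}

\begin{lemma}\label{lOneOfSeven}
Let $\kappa$ be the residue field of a prime of $K$ at which $2$,
$a^3-27$ and all the $u_i$ are units. Then for some $\nu$ the hypothesis
of Proposition~\ref{pConicSplit} holds over $\kappa$, with
$u=u_{i_\nu}$ and $\tilde u=u_{j_\nu}$.
\end{lemma}

\begin{proof}
Since $\kappa$ is finite, $\End_\kappa(E)$ has rank at least $2$
\cite{Ta66}. An endomorphism that kills $E[2]$ is divisible by $2$ in
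$\End_\kappa(E)$. So there is $\theta\in\End_\kappa(E)$ that acts on
$E[2]\simeq\F_2^2$ neither as $0$ nor as $1$. There are three cases.

If $\theta$ has a repeated eigenvalue on $E[2]$, then $\theta$ or
$\theta+1$ acts as a nonzero nilpotent. Its kernel and its image on
$E[2]$ are then generated by the same point $P_{u_i}$, which gives the
pair $(i,i)$.

If the eigenvalues are $0$ and $1$, then $\theta$ and $\theta+1$ act as
complementary projections, onto the subgroups generated by two points
$P_{u_i}$ and $P_{u_j}$ with $i<j$. One of them gives the pair $(i,j)$.

Otherwise $\theta$ permutes the three points of order $2$ cyclically.
After replacing $\theta$ by $\theta^2$ if necessary, we have
$\theta(P_{u_2})=P_{u_1}$. Then $\varphi_{u_1}\circ\theta\colon E\to E'$
kills $P_{u_2}$ and maps $E[2]$ onto $\{O,P_{u_0}\}$. This gives the pair
$(2,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tNumberField}(\ref{iRational})]
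At almost all primes, the reduction of $X$ is birational to the variety
defined by \eqref{fQuadric} and \eqref{fM} over the residue field
$\kappa$. We keep the names $Q$ and $M$ for these reductions. The
functions $x_1,x_2$ are algebraically independent over $\kappa$. Hence
every field factor of $M$ contains $\kappa(E\times E)$, via $(x_1,y_1)$
and $(x_2,y_2)$, and contains $\kappa(E\times E')$, via $(x_1,y_1)$ and
$(x_2,y_3)$. By Lemma~\ref{lOneOfSeven} and
Proposition~\ref{pConicSplit}, one of the seven summands of
\eqref{fQuadric} is isotropic over that factor. So the smooth quadric $Q$
is rational over every field factor of $M$. By
Lemma~\ref{lWeilRational}, the Weil restriction is rational over
$\kappa(t)$, and its total space is rational over $\kappa$.
\end{proof}

\subsection{A model of $X$ at the place $v$.}

Put $\mu_i=u_i\sqrt\varepsilon$ for $i=0,1,2,3$, so that
$u_i^2x_l=\mu_i^2s_l$ for $l=1,2$. For each of our pairs $(i,j)$, define
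\begin{align*}
q_{ij}(\xi,\eta,\zeta)
&=\Bigl(\xi+\frac\eta{\mu_i}+\frac\zeta{\mu_j}\Bigr)^2
-(1+u_i^2x_1)\Bigl(\frac\eta{\mu_i}\Bigr)^2
-(1+u_j^2x_2)\Bigl(\frac\zeta{\mu_j}\Bigr)^2\\
&=\xi^2-s_1\eta^2-s_2\zeta^2+\frac2{\mu_i}\xi\eta+\frac2{\mu_j}\xi\zeta
+\frac{u_2u_0}{u_iu_j}\,\eta\zeta .
\end{align*}
By \eqref{fValuations} we have $v(\mu_i)<1$ for all $i$, so
$2/\mu_i\in\mm$. The coefficient of $\eta\zeta$ equals $1$ for the pair
$(2,0)$. For the other six pairs it has valuation at least
$\frac9{10}-\frac45>0$. Thus $\sum_\nu\lambda_\nu q_{i_\nu j_\nu}$ is a
quadratic form over $R[t_1^{\pm1},\dots,t_5^{\pm1}]$ that is isometric to
\eqref{fQuadric} over $K(t)$, and whose reduction modulo $\mm$ is
\eqref{fSpecialQuadric}.

\begin{proof}[Proof of Theorem~\ref{tNumberField}(\ref{iIrrational})]
Let $\Delta=g_{u_1}(x_1)\,g_{u_1}(x_2)\,g_{u_0}(x_2)$ and
\[
B=R[t_1^{\pm1},\dots,t_5^{\pm1},\Delta^{-1}].
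\]
Since $\varepsilon\in\mm$, we have $\Delta\equiv1$ modulo $\mm$, so the
special fibre of $\Spec B$ is $\T$. The form
$\sum_\nu\lambda_\nu q_{i_\nu j_\nu}$ defines a quadric bundle
$\QQ\subset\P^{20}_B$. Its fibres are smooth in characteristic $0$,
because all diagonal entries of \eqref{fQuadric} are units in
$B\otimes_RK$. Its special fibre is the variety $V$ of
Proposition~\ref{pQuadricWild}. So $\QQ$ is flat over $B$ with
geometrically integral fibres.

Let $B'$ be obtained from $B$ by adjoining $z_1,z_2,z_3$ subject to
\begin{gather*}
z_1^2+(ax_1+1)z_1=x_1^3,\qquad z_2^2+(ax_2+1)z_2=x_2^3,\\
z_3^2+(a'x_2+1)z_3=x_2^3 .
\end{gather*}
The discriminants of these equations are the three factors of $\Delta$.
Hence $B'$ is finite \'etale over $B$, with generic fibre $M$. Modulo
$\mm$ the equations become $z_l^2+z_l=0$, so the special fibre of
$\Spec B'$ consists of eight copies of $\T$.

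Now put $\XX=\Res_{B'/B}\QQ_{B'}$. It is flat and projective over $B$
with geometrically integral fibres. It is therefore flat and
quasi-projective over $R$ with geometrically integral fibres. Its generic
fibre is birational to $X$, and its special fibre is the eightfold fibre
power of $V$ over $\T$. This fibre power is proper over $\T$. Its generic
fibre over $\T$ is geometrically integral, so its function field is
separable over $k(\T)$. It is wild at infinity because it maps to $V$.
We conclude by Theorem~\ref{tCriterion}.
\end{proof}

\begin{remark}
The curve $E$ has good supersingular reduction at $v$, and $v(a)$ is the
valuation of its Hasse invariant. The point $P_{u_1}$ generates the
canonical subgroup in the sense of \cite[Ch.~3]{Ka73}. What the argument
uses is the inequality $v(u_iu_j)<1$ for all seven pairs, which holds
because $\frac12<v(a)<\frac23$. It expresses that the seven quaternion
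algebras are wildly ramified along the special fibres of $E\times E$ and
$E\times E'$. Brauer classes of this kind are studied systematically in
\cite{BN23}, by means of Kato's refined Swan conductor.
\end{remark}

\section{Examples over function fields}\label{sFunctionField}

In characteristic $p$ a single class of order $p$ can be used, because an
ordinary elliptic curve over a finite field has a power of Frobenius that
fixes its rational points of order $p$. For the behaviour of $p$-primary
Brauer groups of abelian varieties under specialization, compare
\cite{DA24}.

\begin{theorem}\label{tFunctionField}
For every prime $p$ there are a global field $K$ of characteristic $p$
and a smooth projective variety $X$ over $K$ such that:
\begin{enumerate}
\item at almost all places of $K$, the reduction of $X$ is rational over
the residue field;
\item $X_{\ol K}$ is not universally $\CH_0$-trivial.
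\end{enumerate}
One can take $\dim X=4p-2$ for $p$ odd, and $\dim X=11$ for $p=2$.
\end{theorem}

Throughout this Section, $R$ is the local ring of a global field $K$ of
characteristic $p$ at a place, with maximal ideal $\mm$ and residue field
$k$. A bar denotes reduction modulo $\mm$. We will repeatedly replace $K$
by a finite extension, and $R$ by the local ring at a place above it. We
refer to this as \emph{enlarging $K$}.

\subsection{An elliptic curve and an algebra of degree $p$.}

We need an elliptic curve $E$ over $R$ with ordinary generic fibre and
supersingular special fibre. We also need a cyclic cover
\[
\CC\colon\ z^m=h(r)
\]
of degree $m$ prime to $p$, finite \'etale over an open subscheme
$\UU\subset\mathbb A^1_R$ that meets the special fibre, together with a
morphism $\rho\colon\CC\to E$ that is an open immersion on special
fibres.

For $p$ odd, let $E$ be the Legendre curve $y^2=x(x-1)(x-\lambda)$ over
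the local ring of $\F_p[\lambda]$ at a supersingular point. We take
$m=2$, $h=r(r-1)(r-\lambda)$ and $\rho(r,z)=(r,z)$.

For $p=2$, let $E$ be the curve $y^2+axy+y=x^3$ over $\F_2[a]_{(a)}$. We
take $m=3$ and $h=r^2(r+1)/(r+a^3)$, and define $\rho$ by
\[
y=\frac{r^2+r}{r+a^3},\qquad x=z+\frac{ay}z .
\]
This does map to $E$: we have $z^3=ry$, and so
\[
x^3+axy=z^3+\frac{a^3y^3}{z^3}=y\Bigl(r+\frac{a^3y}r\Bigr)=y(y+1).
\]
On the special fibre, $\rho$ is the open immersion
$(r,z)\mapsto(z,r+1)$. In both cases $\UU$ is the locus where $h$ is
regular and invertible.

After enlarging $K$, there is a point $P\in E(K)$ of order $p$. Let
$P^{(p)}$ be its image under the relative Frobenius $E_K\to E_K^{(p)}$.
The Verschiebung $E_K^{(p)}\to E_K$ is an \'etale cyclic cover of degree
$p$, and its kernel is generated by $P^{(p)}$. Let $A$ be the local ring
of $E$ at the generic point of the special fibre.

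\begin{lemma}\label{lLocalForms}
After enlarging $K$, there are $0\ne\gamma\in\mm$ and $f,g\in A$, with
$d\bar f\ne0$ and $d\bar g\ne0$, such that:
\begin{enumerate}
\item the extension of $K(E)$ given by the Verschiebung is the
Artin--Schreier extension defined by $f/\gamma^p$;
\item $1+\gamma g$ is a normalized function for $P$ multiplied by a
$p$-th power.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be a generator of $H^0(E,\Omega^1_{E/R})$ and $\eta$ the
dual generator of $H^1(E,\OO_E)$. Frobenius sends $\eta$ to $H\eta$,
where the Hasse invariant $H$ is a nonzero element of $\mm$.

Let $g_0$ be a function on $E_K$ with divisor $p(P)-p(O)$, scaled to be a
unit in $A$. After enlarging $K$ it is normalized. The form $d\log g_0$
is regular, and it is nonzero since $P\ne O$. Write it as $\gamma\omega$.
The Cartier operator fixes this form and is dual to Frobenius
\cite{Se58}. This gives $\gamma^p=\gamma H$, that is,
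\begin{equation}\label{fHasse}
\gamma^{p-1}=H .
\end{equation}
In particular $\gamma\in\mm$.

Choose $\xi\in A$ with $d\bar\xi\ne0$. Then $1,\xi,\dots,\xi^{p-1}$ is a
basis of $A$ over the corresponding local ring $A'$ of $E^{(p)}$, and $d$
is $A'$-linear. Write $g_0=\sum_i b_i\xi^i$ with $b_i\in A'$. From
$dg_0=\gamma g_0\omega$ we see that $b_i\in\gamma A'$ for $i\ge1$. Hence
$g_0=b_0(1+\gamma g)$ with $g\in A$. The element $b_0$ lies in the
compositum $K\cdot K(E)^p$, so it becomes a $p$-th power after enlarging
$K$. This proves (2). Moreover $dg=(1+\gamma g)\omega$, so
$d\bar g=\bar\omega\ne0$.

Now cover $E$ by two affine open subsets $U_1,U_2$ that meet the special
fibre, and represent $\eta$ by $\theta\in\OO(U_1\cap U_2)$. Then
$\theta^p-H\theta=f_1-f_2$ with $f_i\in\OO(U_i)$. By \eqref{fHasse},
\[
(\theta/\gamma)^p-\theta/\gamma=f_1/\gamma^p-f_2/\gamma^p .
\]
So the Artin--Schreier covers defined by the $f_i/\gamma^p$ glue to an
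\'etale $\Z/p$-cover of $E_K$. It is geometrically nontrivial, because
its class maps to $\eta/\gamma\ne0$ in $H^1(E_K,\OO)$. Geometrically, the
Verschiebung is the only connected \'etale cyclic cover of degree $p$ of
an ordinary elliptic curve. Hence (1) holds for $f=f_1$ after enlarging
$K$.

Finally, suppose that $d\bar f_1=0$. Then $\bar f_1=e^p$ with $e$ regular
on the special fibre of $U_1$. It follows that
$\bar f_2=(e-\bar\theta)^p$, so $e-\bar\theta$ is regular on the special
fibre of $U_2$. This makes $\bar\theta$ a coboundary, contradicting
$\bar\eta\ne0$.
\end{proof}

We regard $f$ as a function on the first factor of $E\times E$ and $g$ as
a function on the second factor, and define the algebra
\[
D=[\,f/\gamma^p,\ 1+\gamma g\,)\qquad\text{over }K(E\times E).
\]
It extends to an Azumaya algebra of degree $p$ on $E_K\times E_K$. This
is the cyclic algebra built from the \'etale cover of the first factor
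and the $p$-torsion line bundle $\OO((P)-(O))$ on the second.

\begin{proposition}\label{pDSplit}
At almost all places of $K$, the reduction of $D$ is split.
\end{proposition}

\begin{proof}
At almost all places, statements (1) and (2) of Lemma~\ref{lLocalForms}
remain true over the residue field $\kappa$, and $P$ still has order $p$.
Let $q=|\kappa|$. We apply Lemma~\ref{lNorm} to the cyclic extension
$\kappa(E^{(p)})/\kappa(E)$ given by the Verschiebung, with $\sigma$ the
translation by $P^{(p)}$. The iterated relative Frobenius
$E^{(p)}\to E^{(q)}=E$ sends $P^{(p)}$ to $P$, since $P$ is
$\kappa$-rational. So it is a point $Q\in E(\kappa(E^{(p)}))$ with
$\sigma Q=Q+P$. Hence $1+\gamma g$ is a norm from the Artin--Schreier
extension, and $D$ is split.
\end{proof}

\subsection{A model over a torus.}

Enlarge $K$ so that $\gamma^{p-1}=\varepsilon^2$ with
$\varepsilon\in\mm$, and so that $\gamma$ and $\varepsilon$ are $p$-th
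powers. By \eqref{fCyclic} and \eqref{fWeyl},
\begin{equation}\label{fDWeyl}
D\simeq\W\Bigl(\frac{f}{\gamma^p(1+\gamma g)},\,1+\gamma g\Bigr)
\simeq\W\Bigl(\frac{f}{\varepsilon(1+\gamma g)},\,\frac g\varepsilon\Bigr).
\end{equation}

We pull $f$ and $g$ back to $\CC$ by $\rho$. Shrinking $\UU$, we may
assume that $\UU=\Spec R[r,1/d(r)]$ for a polynomial $d$ with
$\bar d\neq0$, and that $f$ and $g$ are regular on $\CC$. We may also
assume that $1+\gamma g$, $df/dr$ and $dg/dr$ are units on $\CC$. After
enlarging $K$, choose $r_0\in\UU(R)$ over which $\CC$ splits into sections
$c_1,\dots,c_m$.

We use the notation \eqref{fS} with $n=2$. Put
$r_l=r_0+\varepsilon s_l$ for $l=1,2$, and
\[
B=R[t_1^{\pm1},t_2^{\pm1},1/d(r_1)d(r_2)].
\]
The special fibre of $\Spec B$ is $\T$. Let $\Spec B'$ be the pullback of
$\CC\times\CC$ along $(r_1,r_2)\colon\Spec B\to\UU\times\UU$. It is an
\'etale cover of degree $m^2$, and $\rho\times\rho$ maps it to
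$E\times E$. Let $M=B'\otimes_BK(t_1,t_2)$. Since $r_1$ and $r_2$ are
algebraically independent, every field factor of $M$ contains
$K(E\times E)$. The same holds for the reductions at almost all places.

\begin{lemma}\label{lModel}
After enlarging $K$, there are $a_1,a_2\in B'$ such that
$D_M\simeq\W(a_1,a_2)_M$, with the following property. The special fibre
of $\Spec B'$ consists of $m^2$ copies of $\T$, and on each of them
$\bar a_l$ is a nonzero constant multiple of $s_l$, for $l=1,2$.
\end{lemma}

\begin{proof}
Modulo $\varepsilon\mm$, the scheme $\Spec B'$ is a disjoint union of
copies of $\Spec B$, indexed by the pairs $(c_i,c_j)$. Write $f',g'$ for
the derivatives with respect to $r$. Since $\gamma\in\mm$, Taylor
expansion on the copy $(c_i,c_j)$ gives
\[
\frac f{1+\gamma g}\equiv\frac{f(c_i)}{1+\gamma g(c_j)}
+\varepsilon f'(c_i)s_1,\qquad
g\equiv g(c_j)+\varepsilon g'(c_j)s_2\pmod{\varepsilon\mm}.
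\]
Enlarge $K$ so that the finitely many constant terms are $p$-th powers in
$R$. By the Chinese remainder theorem there are $e_1,e_2\in B'$ such
that, on each copy, $e_1^p$ and $e_2^p$ are congruent to these constant
terms modulo $\varepsilon\mm$. Put
\[
a_1=\frac1\varepsilon\Bigl(\frac f{1+\gamma g}-e_1^p\Bigr),\qquad
a_2=\frac1\varepsilon\,(g-e_2^p).
\]
These elements lie in $B'$ and have the required reductions. As
$\varepsilon$ is a $p$-th power, \eqref{fWeyl} and \eqref{fDWeyl} give
$D_M\simeq\W(a_1,a_2)_M$.
\end{proof}

Let $\mathscr P$ be the Severi--Brauer scheme of $\W(a_1,a_2)$ over $B'$,
and put $\XX=\Res_{B'/B}\mathscr P$. It is smooth and projective over
$B$, with geometrically integral fibres of dimension $m^2(p-1)$.

\subsection{A smooth projective model.}

\begin{lemma}\label{lSmoothModel}
After enlarging $K$, the variety $\XX_K$ is birational to a smooth
projective variety $X$.
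\end{lemma}

\begin{proof}
It suffices to work over $\ol K$. Let $C$ be the smooth projective model
of $\CC_{\ol K}$. It is a $\mu_m$-cover of $\P^1$, and $\rho$ extends to
a morphism $C\to E_{\ol K}$. Let $S_0\subset\P^2\times\P^1\times\P^1$ be
the closure of the graph of $(r_1,r_2)$. Let $S$ be the minimal
resolution of the normalization of $S_0$ in $M\otimes_K\ol K$; we allow
$S$ to be disconnected. The group $G=\mu_m\times\mu_m$ acts on $S$, and
$S$ maps to $C\times C$ and hence to $E_{\ol K}\times E_{\ol K}$.

Since $D$ extends to an Azumaya algebra on the latter surface, we obtain
a Severi--Brauer scheme $Z\to S$ with generic fibre that of $D$. Let $Y$
be the fibre product over $S$ of the schemes $\sigma^*Z$, for
$\sigma\in G$. It is smooth and projective, and $G$ acts on it
generically freely by permuting the factors. By Galois descent, the
generic fibre of $Y/G\to\P^2$ is the Weil restriction of the generic
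fibre of $Z$. Thus $Y/G$ is birational to $\XX_{\ol K}$, and
Theorem~\ref{tTame} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tFunctionField}]
Let $X$ be as in Lemma~\ref{lSmoothModel}. Its dimension is
$2+m^2(p-1)$. At almost all places, the reduction of $X$ is birational to
the total space of the Weil restriction, along the reduction of $M$, of
the Severi--Brauer variety of the reduction of $D$. By
Proposition~\ref{pDSplit} this Severi--Brauer variety is a projective
space. So (1) follows from Lemma~\ref{lWeilRational}.

By Lemma~\ref{lModel}, the special fibre of $\XX$ is a fibre product over
$\T$ of $m^2$ Severi--Brauer schemes as in Proposition~\ref{pWeylWild}.
It is therefore smooth and proper over $\T$, and wild at infinity. Now
(2) follows from Theorem~\ref{tCriterion}.
\end{proof}

\section{Arbitrary global fields}\label{sGlobal}

\begin{theorem}\label{tMain}
Over every global field $K$ there is a smooth projective variety $X$ such
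that:
\begin{enumerate}
\item at all but finitely many places of $K$, the reduction of $X$ is
rational over the residue field;
\item $X_{\ol K}$ is not universally $\CH_0$-trivial; in particular, it
is neither stably rational nor retract rational.
\end{enumerate}
\end{theorem}

\begin{proof}
Both properties are preserved by finite extensions of $K$. So we may
assume that $K$ is $\Q$ or a rational function field over $\F_p$. Let
$X'$ be the variety over a global field $K'$ provided by
Theorem~\ref{tNumberField} or Theorem~\ref{tFunctionField}. We can regard
$K'$ as a finite separable extension of $K$; in characteristic $p$ this
is done by choosing a separating element of $K'$. Put
$X=\Res_{K'/K}X'$, which is a smooth projective variety.

At almost all places of $K$, the reduction of $X$ is the Weil restriction
of the reductions of $X'$ at the places above it. This gives (1), by
Lemma~\ref{lWeilRational}. Over $\ol K$, the variety $X$ is a product
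with $X'_{\ol K}$ as one of its factors. Hence $\CH_0(X'_F)$ is a direct
summand of $\CH_0(X_F)$, compatibly with the degree, for every field
$F\supset\ol K$. This gives (2).
\end{proof}

Stable rationality is insensitive to extensions of algebraically closed
fields. So the variety over $\Q$ is not stably rational over $\C$. In
characteristic $p$, spreading out gives the following.

\begin{corollary}\label{cFamily}
For every prime $p$ there is a smooth projective family $\XX\to C$ over a
smooth connected curve over $\ol{\F}_p$ with the following property. Let
$\Omega\supset\ol{\F}_p$ be an algebraically closed field and
$c\in C(\Omega)$. If $c\in C(\ol{\F}_p)$, then $\XX_c$ is rational.
Otherwise $\XX_c$ is not stably rational. In particular, neither
rationality nor stable rationality is a deformation invariant of smooth
projective varieties in characteristic $p$, including $p=2$.
\end{corollary}

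\begin{proof}
Spread out the variety of Theorem~\ref{tFunctionField} over a curve,
remove the finitely many exceptional places, and pass to a connected
component over $\ol{\F}_p$. A point of $C(\Omega)$ that is not defined
over $\ol{\F}_p$ lies over the generic point of $C$.
\end{proof}

\begin{remark}
We have not tried to minimize the dimension of the examples, and we do
not know the smallest dimension in which they exist. Taking products with
projective spaces gives examples in all larger dimensions. Our argument
says nothing about the reductions at the finitely many excluded places.
\end{remark}

\end{document}
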